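\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ap}{\mathcal A^p_\mu}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Hol}{Hol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Zero-free and invertible non-cyclic functions]
{Zero-free and invertible non-cyclic functions in Banach spaces of analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Banach space of analytic functions in the disc which contains the constants and is invariant under the shift contains a non-cyclic function without zeros. This solves Levin's problem and answers a question of Esterle on the division property. In Bergman spaces with an arbitrary radial weight we construct invertible non-cyclic functions, and use them to generate invariant subspaces of every index.
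\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a Banach space of functions analytic in the unit disc $\D$. We call $E$ \emph{admissible} if convergence in $E$ implies uniform convergence on compact subsets of $\D$, if $1\in E$, and if $zE\subset E$. Multiplication by $z$ is then a bounded operator $M_z$, by the closed graph theorem.

For $f\in E$ let $[f]$ be the closure of the set of polynomial multiples of $f$. The function $f$ is \emph{cyclic} if $[f]=E$, \emph{zero-free} if it has no zeros in $\D$, and \emph{invertible} if $1/f\in E$. A closed subspace $\mathcal M\subset E$ is \emph{$z$-invariant} if $z\mathcal M\subset\mathcal M$, and its \emph{index} is $\ind\mathcal M=\dim\mathcal M/z\mathcal M$. It has the \emph{division property} if
$$
g\in\mathcal M,\quad \lambda\in\D,\quad g(\lambda)=0
\quad\Longrightarrow\quad \frac{g}{z-\lambda}\in\mathcal M .
$$

The basic examples are the weighted Hardy spaces
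$$
H^2_\sigma=\Bigl\{\sum_{n\ge0}a_nz^n:\sum_{n\ge0}|a_n|^2\sigma_n^2<\infty\Bigr\},
\qquad \sup_n\frac{\sigma_{n+1}}{\sigma_n}<\infty,\quad \sigma_n^{1/n}\to1,
$$
and the weighted Bergman spaces
$$
\Ap=\Bigl\{f\in\Hol(\D):\|f\|_p^p=\int_\D|f|^p\,d\mu<\infty\Bigr\},\qquad 1\le p<\infty .
$$
Here $\mu$ is a \emph{radial weight}, by which we mean a rotation invariant probability measure on $\D$ with $\mu\{r<|z|<1\}>0$ for every $r<1$. This includes, after normalization, every finite measure with a positive radial density $e^{-ph(|z|)}$.

A cyclic function is zero-free. Two classical questions concern the converse.
\begin{itemize}
\item[(A)] Does $E$ contain a zero-free function which is not cyclic?
\item[(B)] Does $E$ contain an invertible function which is not cyclic?
\end{itemize}

Question (A) is the strong form of a problem attributed to B.~Ya.~Levin, who asked for proper $z$-invariant subspaces without common zeros in weighted spaces; see \cite{N,Es}. In $H^2$ one can take a singular inner function. In general no such supply is at hand, and in the Fr\'echet space $\Hol(\D)$ all zero-free functions are cyclic. N.~Nikolski \cite{N} answered (A) for classes of regular weights. A.~Atzmon obtained subspaces with the division property for logarithmically convex weights; see \cite{At,Es}. Invariant subspaces of large index exist in great generality, by the work of C.~Apostol, H.~Bercovici, C.~Foia\c s and C.~Pearcy \cite{ABFP} and of A.~Borichev \cite{B}, but such subspaces never have the division property.

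J.~Esterle and A.~Volberg \cite{EV1,EV2} related the division property to translation invariant subspaces of weighted sequence spaces. By their results, a weighted Hardy space with no non-trivial $z$-invariant subspace having this property would give an invertible Hilbert space operator which shares no non-trivial invariant subspace with its inverse. In 2020, Esterle \cite{Es} recorded the existence of such subspaces as an open problem for weighted Hardy spaces, and posed it for general Banach spaces.

Question (B) was asked for the Bergman space by A.~Shields \cite{Sh}. A.~Borichev and H.~Hedenmalm \cite{BH} found invertible non-cyclic functions in the standard Bergman spaces. A.~Borichev, H.~Hedenmalm and A.~Volberg \cite{BHV} did so for a class of rapidly decreasing radial weights, and used these functions to produce subspaces of higher index. Both constructions depend on the rate of decay of the weight.

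We answer (A) for every admissible space, and (B) for every radial weight, with no condition on its decay or regularity.

Our use of rings of peaks for question (B) is suggested by the method of A.~Borichev, R.~Dhuez and K.~Kellay \cite{BDK}, which develops that of Yu.~Lyubarskii and K.~Seip \cite{LS}. From factors depending on $z^N$, one for each of a sequence of rings, they build peak functions that match a radial weight up to a constant factor. They solve an interpolation problem approximately by a sum of peak functions, and then repeat the procedure with the error. Two differences should be noted. The peak functions of \cite{BDK} come from atomizing the Riesz measure of a regular weight, and so have many zeros. We obtain a zero-free ring of peaks from a convex extremal problem instead, and this also removes the need for regularity. Next, adding corrections would create zeros, so we put them in the exponent. For question (A) we also work in the exponent: cyclicity itself supplies the corrections, and Ekeland's principle replaces the iteration.

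Two further ideas are borrowed. Building functions together with their annihilating functionals by successive approximation is the technique of S.~Brown \cite{Br}; see also \cite{ABFP}. Exponential variations of zero-free extremal functions, and their connection with cyclicity in the classical Bergman space, appear in the work of D.~Aharonov, C.~B\'en\'eteau, D.~Khavinson and H.~Shapiro \cite{ABKS}.

Section~\ref{main} states the results. Peak functions are constructed in Section~\ref{peak}, and their balayage is studied in Section~\ref{bal}. Section~\ref{corr} contains the correction step. Question (A) is settled in Section~\ref{zf}, which can be read on its own, and question (B) in Section~\ref{index}. We do not treat (B) for non-radial weights or for $p<1$.

\section{Main results}\label{main}

\begin{thm}\label{A}
Let $E$ be admissible. For every $g\in E\setminus\{0\}$ there is a zero-free function $f\in E$ such that $g\notin[f]$. In particular, $E$ contains a zero-free non-cyclic function.
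\end{thm}

\begin{cor}\label{div}
If an admissible space $E$ has the division property, then it has a closed $z$-invariant subspace $\mathcal M\ne\{0\},E$ which has the division property and no common zeros in $\D$.
\end{cor}

The spaces in Esterle's question are the Banach spaces of analytic functions on which $M_z$ and the backward shift $Lg=(g-g(0))/z$ are bounded and have spectrum $\overline\D$. They satisfy the hypotheses of Corollary~\ref{div}. Indeed, some $g\in E$ has $g(0)\ne0$, so the identity $g-zLg=g(0)$ shows that $1\in E$. Also, $g/(z-\lambda)=L(I-\lambda L)^{-1}g$ when $g(\lambda)=0$. Thus the answer to that question is always positive.

\begin{thm}\label{B}
Let $\mu$ be a radial weight and let $1\le p<\infty$. There are invertible functions $f_1,f_2,\ldots$ in $\Ap$, none of them cyclic, such that the closed linear span of the subspaces $[f_i]$, $i\le n$, has index $n$ for every $n$, $1\le n\le\infty$.
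\end{thm}

If $\mu$ is allowed to charge the unit circle, the closure of the polynomials in $L^p(\mu)$ is the Hardy space $H^p$, where invertible functions are outer and hence cyclic. So among these radial spaces, $H^p$ is the only one in which invertibility implies cyclicity.

\section{Peak functions}\label{peak}

In Sections~\ref{peak}--\ref{corr} a radial weight $\mu$ is fixed. Let $m$ be normalized Lebesgue measure on the unit circle $\T$, let $P(z,\zeta)=(1-|z|^2)/|\zeta-z|^2$, and let $P[a]$ be the Poisson integral of a measure or a function $a$ on $\T$. The \emph{balayage} of $F\in L^1(\mu)$ is
$$
BF(\zeta)=\int_\D P(z,\zeta)F(z)\,d\mu(z),\qquad\zeta\in\T .
$$
We have $B1=1$, because $\mu$ is radial. By Fubini's theorem,
\begin{equation}\label{dual}
\|BF\|_{L^1(\T)}\le\|F\|_{L^1(\mu)},\qquad
\int_\T\varphi\,BF\,dm=\int_\D P[\varphi]\,F\,d\mu
\end{equation}
for bounded $\varphi$. The identity also holds whenever $\varphi,F\ge0$. A function on $\D$ or on $\T$ is \emph{$N$-symmetric} if it is invariant under the rotation by $2\pi/N$.

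Put
$$
G=\{e^{ix}:|x|\le1/8\},\qquad \theta=m(G)=\frac1{8\pi}.
$$
For a positive measure $a$ on $G$ of total mass $K$ set $v_a=P[a]-K$. This is a harmonic function with
\begin{equation}\label{va}
v_a(0)=0,\qquad v_a\ge-K,\qquad |v_a(w)|\le\frac{2K|w|}{1-|w|}.
\end{equation}
We first show that its negative values are controlled by its positive values.

\begin{lem}\label{neg}
Let $\phi(y)=(e^y-1)^+$. For $0\le\rho<1$,
$$
\int_\T\phi\bigl(-v_a(\rho\zeta)\bigr)\,dm(\zeta)\le27\int_\T\phi\bigl(v_a(\rho\zeta)\bigr)\,dm(\zeta).
$$
\end{lem}

\begin{proof}
Write $v=v_a$ and $P_\rho(x)=P(\rho,e^{ix})$, and let $I$ be the integral on the right. We have
$$
v(\rho e^{ix})=\int_{|s|\le1/8}\bigl(P_\rho(x-s)-1\bigr)\,da(e^{is}).
$$

Let $\rho\ge1/2$. Since $P_{1/2}(x)\ge2$ for $|x|\le1/4$, the harmonic measure of $G$ at $e^{is}/2$ is at least $2\theta$ for $|s|\le1/8$. The same is true at $\rho e^{is}$, because
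$$
\int_0^\alpha P_\rho(x)\,dx=2\arctan\Bigl(\frac{1+\rho}{1-\rho}\tan\frac\alpha2\Bigr),\qquad0\le\alpha<\pi,
$$
increases with $\rho$. Hence the mean of $v(\rho\,\cdot)$ over $G$ is at least $K$. As $\phi$ is convex and non-decreasing, Jensen's inequality gives $\phi(-v)\le\phi(K)\le I/\theta$.

Let $\rho<1/2$. For $|y|\le1/2$ we have $\cos2y>\rho^2$, and so
$$
P_\rho(y)+P_\rho(y+\pi)=2P_{\rho^2}(2y)\ge2 .
$$
It follows that
\begin{equation}\label{refl}
-v(-\rho e^{ix})\le v(\rho e^{ix}),\qquad|x|\le3/8 .
\end{equation}
If $3/8<|x|\le\pi$ and $|x'|,|s|\le1/8$, then $e^{ix}$ is farther from $e^{is}$ than $e^{ix'}$ is. Thus $P_\rho(x-s+\pi)\ge P_\rho(x'-s+\pi)$, and by \eqref{refl},
$$
-v(-\rho e^{ix})\le-v(-\rho e^{ix'})\le v(\rho e^{ix'}).
$$
Applying $\phi$ and averaging in $x'$, we get $\phi(-v(-\rho e^{ix}))\le I/\theta$ for these $x$. Together with \eqref{refl}, this bounds the integral on the left by $(1+1/\theta)I\le27I$.
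\end{proof}

The next proposition gives a ring of $N$ peaks. Multiplying $\mu$ by $e^{u_N}$ adds a mass close to $t$ near the circle. The essential point is (iii): the balayage of this mass is at least $t$ on a set whose measure does not depend on $N$, $t$ or $\mu$.

\begin{prop}\label{ring}
For every $t>0$ there are $N$-symmetric real harmonic functions $u_N$ in $\D$, $N\ge1$, such that, with $F_N=(e^{u_N}-1)^+$,
\begin{itemize}
\item[(i)] $u_N\to0$ uniformly on compact subsets of $\D$;
\item[(ii)] $\int F_N\,d\mu\to t$, and $\int(e^{-u_N}-1)^+\,d\mu\le27\int F_N\,d\mu<\infty$;
\item[(iii)] $BF_N\ge t$ almost everywhere on the set $\{\zeta\in\T:\zeta^N\in G\}$, which has measure $\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $N$. For $K\ge0$ let
$$
\Phi(K)=\min\Bigl\{\int_\D e^{v_a(z^N)}\,d\mu(z):\ a\ge0\text{ a measure on }G,\ a(G)=K\Bigr\}.
$$
The minimum is attained, by weak* compactness and Fatou's lemma. Jensen's inequality and the choice of a uniform measure on $G$ give $1\le\Phi(K)\le e^{K/\theta}$. Since $v_a$ depends linearly on $a$, the function $\Phi$ is convex. Hence $\Phi$ is continuous on $[0,\infty)$, and $\Phi(0)=1$.

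For $0\le\rho<1$,
$$
\int_\T v_a(\rho\zeta)\RE\zeta\,dm(\zeta)=\rho\int_G\RE\zeta\,da(\zeta)\ge\frac{\rho K}2 .
$$
As $v_a(\rho\,\cdot)$ has mean zero, its positive part has mean at least $\rho K/4$. From $e^y\ge y^+$ we obtain
\begin{equation}\label{low}
\Phi(K)\ge\frac K4\int_\D|z|^N\,d\mu(z).
\end{equation}
So there is $K=K_N>0$ with $\Phi(K)=1+t$. Take a minimizing measure $a$ for this $K$, and put $u_N(z)=v_a(z^N)$.

If $r<r'<1$, then the integral in \eqref{low} is at least $(r')^N\mu\{|z|>r'\}$. Hence $K_Nr^N\to0$, and (i) follows from \eqref{va}. Next,
$$
\int F_N\,d\mu=t+\int(1-e^{u_N})^+\,d\mu\to t
$$
by (i) and bounded convergence. The inequality in (ii) follows by integrating Lemma~\ref{neg} with $\rho=|z|^N$.

To prove (iii), write $u=u_N$, and let $\varphi\ge0$ be a bounded function supported by $G$ with $\int\varphi\,dm=1$. For $0<\ve<1$ the measure $(1-\ve)a+\ve K\varphi\,m$ competes in the definition of $\Phi(K)$. It corresponds to the function $u+\ve H$, where
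$$
H(z)=K\,P[\varphi](z^N)-K-u(z)
$$
is bounded above. By minimality,
$$
\int e^u\,\frac{e^{\ve H}-1}{\ve}\,d\mu\ge0 .
$$
As $\ve\downarrow0$ the integrand decreases to $e^uH$, and it is bounded above by a constant multiple of $e^u$. By monotone convergence, $\int e^uH\,d\mu\ge0$. Since $ue^u\ge e^u-1$, we have $\int ue^u\,d\mu\ge0$, and therefore
$$
\int P[\varphi](z^N)\,e^{u(z)}\,d\mu(z)\ge\int e^u\,d\mu=1+t .
$$
The function $P[\varphi](z^N)$ is the Poisson integral of $\varphi(\zeta^N)$. By symmetry, $B(e^u)(\zeta)=b(\zeta^N)$ for some $b\in L^1(\T)$. Thus, by \eqref{dual}, the last inequality says that $\int\varphi\,b\,dm\ge1+t$. As $\varphi$ is arbitrary, $b\ge1+t$ almost everywhere on $G$. Finally, $BF_N\ge B(e^u)-1$.
\end{proof}

\section{Balayage of peak functions}\label{bal}

The balayage of $F_N$ may be very large on a small set. The first lemma discards the part of $F_N$ responsible for this.

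\begin{lem}\label{select}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Suppose that $F\ge0$, $\int F\,d\mu\le2$, and $BF\ge1$ on a set of measure $\theta$. Then there is a function $F^*$ with $0\le F^*\le F$ and
$$
\|1-BF^*\|_{L^1(\T)}\le1-\gamma .
$$
If $F$ is $N$-symmetric, then so is $F^*$.
\end{lem}

\begin{proof}
Put
$$
Y=\{\zeta\in\T:1\le BF(\zeta)\le4/\theta\},\qquad
\Omega=\{z\in\D:P[1_Y](z)\ge\theta/8\}.
$$
By Chebyshev's inequality, $m(Y)\ge\theta/2$. Hence
$$
\frac\theta2\le\int_YBF\,dm=\int P[1_Y]\,F\,d\mu\le\int_\Omega F\,d\mu+\frac\theta4,
$$
so that $b=B(1_\Omega F)$ satisfies $\int b\,dm\ge\theta/4$.

Choose an absolute constant $\lambda>1$ such that, for each $z\in\D$, the set $\{\zeta\in\T:|\zeta-z|>\lambda(1-|z|)\}$ has harmonic measure at most $\theta/16$ at $z$. For $\varphi\ge0$ in $L^2(\T)$ let
$$
\varphi^\#(\zeta)=\sup\{P[\varphi](z):|\zeta-z|\le\lambda(1-|z|)\}
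$$
be the non-tangential maximal function. If $z\in\Omega$, then $\varphi^\#\ge P[\varphi](z)$ on a subset of $Y$ of harmonic measure at least $\theta/16$ at $z$. Thus $P[\varphi]\le(16/\theta)P[1_Y\varphi^\#]$ on $\Omega$. By \eqref{dual} and the maximal theorem,
$$
\int\varphi\,b\,dm\le\frac{16}\theta\int_Y\varphi^\#\,BF\,dm
\le\frac{64}{\theta^2}\|\varphi^\#\|_{L^2(\T)}\le C\|\varphi\|_{L^2(\T)},
$$
with an absolute constant $C\ge1$. Hence $\|b\|_{L^2(\T)}\le C$. Take $c=\theta/(4C^2)$ and $F^*=c\,1_\Omega F$. Then
$$
\|1-BF^*\|^2_{L^1(\T)}\le\|1-cb\|^2_{L^2(\T)}\le1-\frac{c\theta}2+c^2C^2=1-\frac{c\theta}4 .
$$
The sets $Y$ and $\Omega$ inherit the symmetry of $F$.
\end{proof}

\begin{lem}\label{limits}
Let $\psi\in C(\overline\D)$.
\begin{itemize}
\item[(i)] If $b_N$ are $N$-symmetric and bounded in $L^1(\T)$, then
$$
\int_\T\psi\,b_N\,dm-\int_\T\psi\,dm\int_\T b_N\,dm\to0 .
$$
\item[(ii)] If $H_N$ are bounded in $L^1(\mu)$ and tend to $0$ uniformly on compact subsets of $\D$, then
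$$
\|B(\psi H_N)-\psi\,BH_N\|_{L^1(\T)}\to0 .
$$
\end{itemize}
\end{lem}

\begin{proof}
(i) In the first integral we may replace $\psi$ by its average over the rotations by multiples of $2\pi/N$. These averages converge to $\int\psi\,dm$ uniformly on $\T$.

(ii) The norm is at most
$$
\int_\D|H_N(z)|\int_\T P(z,\zeta)\,|\psi(z)-\psi(\zeta)|\,dm(\zeta)\,d\mu(z).
$$
The inner integral is bounded, and it tends to $0$ uniformly as $|z|\to1$.
\end{proof}

\section{The correction step}\label{corr}

We now modify an invertible function $f$ near the circle so that a fixed part of a given function $R$ on $\T$ becomes the balayage of a function dominated by $|f|^p$. The norm of $1/f$ can increase only by an arbitrarily small amount. We write $\|R\|=\|R\|_{L^1(\T)}$.

\begin{prop}\label{step}
Let $f\in\Ap$ be invertible, $R\in L^1(\T)$, $0<r<1$, and $\ve>0$. There are an invertible $f_*\in\Ap$ and a measurable function $S$, vanishing outside a compact subset of $\{r<|z|<1\}$, such that
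\begin{gather}
|f_*(z)-f(z)|\le\ve,\qquad|z|\le r,\label{sa}\\
\|f_*\|_p^p\le\|f\|_p^p+\|R\|+\ve,\qquad\|1/f_*\|_p^p\le\|1/f\|_p^p+\ve,\label{sb}\\
|S|\le|f_*|^p,\qquad\int|S|\,d\mu\le\|R\|+\ve,\label{sc}\\
\|R-BS\|\le(1-\gamma/5)\|R\|+\ve.\label{sd}
\end{gather}
\end{prop}

\begin{proof}
Since $\ve$ is arbitrary, we may assume that $R$ is continuous. We may also replace $f$ by $f(\rho\,\cdot)$ with $\rho$ close to $1$, because this increases neither $\|f\|_p$ nor $\|1/f\|_p$. Then $U=p\log|f|$ is harmonic in $\D$ and continuous in $\overline\D$. Put $\delta=\ve/30$. We choose parameters $t$, $M$, $N$, in this order.

First we adjust the boundary values of $U$. Fix $\chi,\beta\in C(\T)$ such that
$$
-\tfrac12\le\chi\le1,\qquad\int\chi\,dm=0,\qquad0\le\beta\le1,\qquad\int\beta\,dm=\tfrac15,
$$
and $\chi=1$ on an arc of measure $1/4$ which supports $\beta$. On $\T$ put
$$
W=|R|+\delta,\qquad\Lambda=\log(W/t)-U,
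$$
where $t>0$ is so small that $\Lambda>0$ and $t^{1/2}W^{1/2}e^{-3U/2}\le\delta$ on $\T$. For a positive integer $M$ let $\beta_M(\zeta)=\beta(\zeta^M)$ and
$$
V=U+P\bigl[\Lambda(\zeta)\chi(\zeta^M)\bigr]\in C(\overline\D).
$$
On $\T$ we have $U-\Lambda/2\le V\le U+\Lambda$. Using the maximum principle for the second line, we get
\begin{gather}
te^V\le W\ \text{ on }\T,\ \text{ with equality where }\beta_M\ne0,\label{up}\\
te^{-V}\le\delta\ \text{ in }\overline\D.\label{down}
\end{gather}
As $M\to\infty$, the harmonic functions $V-U$ stay uniformly bounded. They tend to $0$ pointwise in $\D$ by Lemma~\ref{limits}~(i), and hence locally uniformly. Using bounded convergence and Lemma~\ref{limits}~(i) again, we fix $M$ so large that
\begin{equation}\label{M}
\int e^{\pm V}d\mu\le\int e^{\pm U}d\mu+\delta,\qquad
\int_\T|R|\,\beta_M\,dm\ge\frac{\|R\|}5-\delta,
\end{equation}
and that $V-U$ is as small as we wish for $|z|\le(1+r)/2$.

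Next we add a ring of peaks. Take $u_N$ and $F_N$ from Proposition~\ref{ring} for our $t$, and put
$$
w=V-U+u_N,\qquad f_*=f\exp\frac{w+i\tilde w}p,
$$
where $\tilde w$ is the harmonic conjugate of $w$ with $\tilde w(0)=0$. Then $|f_*|^p=e^{V+u_N}$. For large $N$, \eqref{sa} holds by the choice of $M$ and Proposition~\ref{ring}~(i). By \eqref{dual}, both parts of Lemma~\ref{limits}, and \eqref{up},
\begin{equation}\label{mass}
\int e^VF_N\,d\mu=\int_\T B(e^VF_N)\,dm\longrightarrow t\int_\T e^V\,dm\le\|R\|+\delta .
\end{equation}
By \eqref{down} and Proposition~\ref{ring}~(ii),
$$
\limsup_{N\to\infty}\int e^{-V}(e^{-u_N}-1)^+\,d\mu\le27\delta .
$$
Since $e^y\le1+(e^y-1)^+$, these estimates and \eqref{M} give \eqref{sb} for large $N$.

It remains to define $S$. For large $N$, Lemma~\ref{select} applies to $F_N/t$. It gives $N$-symmetric functions $H_N$ with
$$
0\le H_N\le F_N,\qquad\|1-t^{-1}BH_N\|\le1-\gamma .
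$$
Let $\psi=P[\beta_MR/W]$, so that $\psi\in C(\overline\D)$ and $|\psi|\le1$. Put $S_N=\psi e^VH_N$. Then $|S_N|\le e^VF_N\le|f_*|^p$, so by \eqref{mass} the function $S_N$ satisfies \eqref{sc} for large $N$. By \eqref{up}, $\psi e^V=\beta_MR/t$ on $\T$. Lemma~\ref{limits}~(ii) now gives
$$
R-BS_N=(1-\beta_M)R+\beta_MR\,(1-t^{-1}BH_N)+o(1)\quad\text{in }L^1(\T).
$$
We apply Lemma~\ref{limits}~(i) to $b_N=|1-t^{-1}BH_N|$ and use \eqref{M} to obtain
$$
\limsup_{N\to\infty}\|R-BS_N\|\le\int_\T|R|\,(1-\gamma\beta_M)\,dm\le(1-\gamma/5)\|R\|+\delta .
$$
Also, $\int_{|z|\le(1+r)/2}|S_N|\,d\mu\to0$. So we may fix a large $N$, then take $r'<1$ close to $1$, and let $S$ be equal to $S_N$ on $\{(1+r)/2\le|z|\le r'\}$ and to $0$ elsewhere. This $S$ satisfies \eqref{sc} and \eqref{sd}.
\end{proof}

\section{Zero-free non-cyclic functions}\label{zf}

We use I.~Ekeland's variational principle \cite{Ek} in the following form. \emph{If $(Z,\varrho)$ is a non-empty complete metric space and $\Psi:Z\to[0,\infty)$ is continuous, then there is $x\in Z$ such that $\Psi(x)\le\Psi(y)+\frac12\varrho(x,y)$ for all $y\in Z$.}

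\begin{proof}[Proof of Theorem~\ref{A}]
Choose $z_0\in\D$ with $g(z_0)\ne0$, and $z_1\in\D\setminus\{z_0\}$. The function
$$
h(z)=\frac{(z-z_1)g(z)}{(z_0-z_1)g(z_0)}
$$
belongs to $E$, and $h(z_0)=1$, $h(z_1)=0$. It suffices to find a zero-free $f\in E$ with $h\notin[f]$.

Let $Z$ be the set of zero-free functions in $E$ which take the value $1$ at $z_0$. It contains $1$, it does not contain $h$, and it is closed in $E$ by Hurwitz's theorem. By Ekeland's principle there is $f\in Z$ such that
\begin{equation}\label{ek}
\|f-h\|_E\le\|F-h\|_E+\tfrac12\|F-f\|_E,\qquad F\in Z .
\end{equation}
Put $d=\|f-h\|_E>0$.

Suppose that $h\in[f]$. Then $Q_nf\to h-f$ for some polynomials $Q_n$, and evaluation at $z_0$ shows that $Q_n(z_0)\to0$. Taking $Q=Q_n-Q_n(z_0)$ with $n$ large, we get a polynomial with
$$
Q(z_0)=0,\qquad\|Qf-(h-f)\|_E\le d/4 .
$$
For $0<s<1$ the function $F_s=e^{sQ}f=\exp\bigl(sQ(M_z)\bigr)f$ belongs to $Z$, and $F_s=f+sQf+O(s^2)$ in $E$ as $s\to0$. Hence
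\begin{align*}
\|F_s-h\|_E&\le(1-s)d+\tfrac14sd+O(s^2),\\
\|F_s-f\|_E&\le\tfrac54sd+O(s^2).
\end{align*}
Now \eqref{ek} gives $d\le d-sd/8+O(s^2)$, which is false for small $s$.
\end{proof}

The same proof works for spaces on any domain in $\mathbb C^n$ which contain the constants and are invariant under multiplication by the coordinates. It also works when the polynomials in the definition of $[f]$ are replaced by all multipliers of $E$.

\begin{proof}[Proof of Corollary~\ref{div}]
Let $\mathcal M=[f]$, where $f$ is zero-free and non-cyclic. Only the division property needs to be checked. Fix $\lambda\in\D$. By the closed graph theorem, division by $z-\lambda$ is a bounded operator from $\{g\in E:g(\lambda)=0\}$ to $E$. Let $g\in\mathcal M$ with $g(\lambda)=0$, and let $Q_nf\to g$. Since $f(\lambda)\ne0$, we have $Q_n(\lambda)\to0$. Therefore
$$
\frac{Q_n-Q_n(\lambda)}{z-\lambda}\,f\longrightarrow\frac g{z-\lambda}
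$$
in $E$, and $g/(z-\lambda)\in\mathcal M$.
\end{proof}

\section{Invertible functions and subspaces of given index}\label{index}

Let $q$ be the exponent conjugate to $p$. We deduce Theorem~\ref{B} from the following statement.

\begin{prop}\label{bi}
There are invertible functions $f_i\in\Ap$ and functions $g_j\in L^q(\mu)$, $i,j\ge1$, such that for every polynomial $Q$,
\begin{equation}\label{orth}
\int Qf_ig_j\,d\mu=2^{-i}\delta_{ij}\,Q(0).
\end{equation}
\end{prop}

\begin{proof}
Let $(i_k,j_k)$, $k\ge1$, be a sequence in which every pair of positive integers occurs infinitely often. Start with $f_i^0=2^{-i}$, $g_j^0=0$ and $r_0=0$. Step $k$ changes only the functions with indices $i_k$ and $j_k$, respectively. Every $f_i^k$ will be invertible, and every $g_j^k$ will be bounded and compactly supported in $\D$. Put
$$
R^k_{ij}=2^{-i}\delta_{ij}-B(f_i^kg_j^k),\qquad D_k=\sum_{i,j}\|R^k_{ij}\|,
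$$
so that $D_0=1$.

At step $k$ write $(i,j)=(i_k,j_k)$ and $d_k=\|R^{k-1}_{ij}\|$. Choose $r_k<1$, larger than $r_{k-1}$ and $1-1/k$, such that all $g_l^{k-1}$ vanish for $|z|>r_k$ and
\begin{equation}\label{tail}
(d_k+2)\sum_n\bigl\|1_{\{|z|>r_k\}}f_n^{k-1}\bigr\|_p\le2^{-k}.
\end{equation}
This is possible because $\sum_n\|f_n^{k-1}\|_p<\infty$. Then choose $\ve_k\in(0,2^{-k}]$ with
\begin{equation}\label{eps}
\ve_k\sum_l\|g_l^{k-1}\|_{L^1(\mu)}\le2^{-k}.
\end{equation}
Apply Proposition~\ref{step} to $f_i^{k-1}$, $R_{ij}^{k-1}$, $r_k$, $\ve_k$, and set
$$
f_i^k=f_*,\qquad s_k=S/f_*,\qquad g_j^k=g_j^{k-1}+s_k .
$$
By \eqref{sc}, $|s_k|\le|f_*|^{p-1}$. For $p>1$ this gives $|s_k|^q\le|s_kf_*|=|S|$. Thus
\begin{equation}\label{sk}
|s_k|\le1\ \text{ if }p=1,\qquad\int|s_k|^q\,d\mu\le d_k+2^{-k}\ \text{ if }p>1 .
\end{equation}
In both cases $\|s_k\|_{L^q(\mu)}\le d_k+2$.

The only errors that change are
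\begin{align*}
R^k_{ij}&=R^{k-1}_{ij}-BS-B\bigl((f_i^k-f_i^{k-1})g_j^{k-1}\bigr),\\
R^k_{il}&=R^{k-1}_{il}-B\bigl((f_i^k-f_i^{k-1})g_l^{k-1}\bigr),\qquad l\ne j,\\
R^k_{nj}&=R^{k-1}_{nj}-B(f_n^{k-1}s_k),\qquad n\ne i .
\end{align*}
By \eqref{sa} and \eqref{eps}, the terms containing $f_i^k-f_i^{k-1}$ have total norm at most $2^{-k}$. By \eqref{tail} and H\"older's inequality, the same is true of the terms containing $s_k$. Together with \eqref{sd}, this gives
$$
D_k\le D_{k-1}-\frac\gamma5\,d_k+3\cdot2^{-k}.
$$
Consequently,
\begin{equation}\label{sum}
\sum_{k\ge1}d_k\le20/\gamma .
\end{equation}

We now pass to the limit for arbitrary fixed $i$ and $j$. By \eqref{sa}, the functions $f_i^k$ converge locally uniformly to an analytic function $f_i$, and
\begin{equation}\label{close}
|f_i-f_i^k|\le2^{-k}\quad\text{for }|z|\le r_{k+1}.
\end{equation}
By \eqref{sb}, \eqref{sum} and Fatou's lemma, both $|f_i|^p$ and $|f_i|^{-p}$ are $\mu$-integrable. In particular $f_i\not\equiv0$, so $f_i$ is zero-free by Hurwitz's theorem. Hence $f_i$ is invertible.

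The function $s_k$ vanishes outside $\{r_k<|z|\le r_{k+1}\}$, and these annuli are disjoint. By \eqref{sk} and \eqref{sum},
$$
g_j=\sum_{k:\,j_k=j}s_k\in L^q(\mu),\qquad g_j^k=1_{\{|z|\le r_{k+1}\}}\,g_j .
$$
In view of \eqref{close}, $f_i^kg_j^k\to f_ig_j$ in $L^1(\mu)$. Therefore $R^k_{ij}$ converges in $L^1(\T)$ to $2^{-i}\delta_{ij}-B(f_ig_j)$. On the other hand, $\|R_{ij}^{k-1}\|=d_k$ for infinitely many $k$, and $d_k\to0$. Thus $B(f_ig_j)=2^{-i}\delta_{ij}$, and \eqref{orth} follows from \eqref{dual} with $\varphi=Q|_\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $f_i$ and $g_j$ from Proposition~\ref{bi}, and consider the bounded functionals $\ell_j(F)=\int Fg_j\,d\mu$ on $\Ap$. If $j\ne i$, then by \eqref{orth} the functional $\ell_j$ vanishes on $[f_i]$ but not at $f_j$. Hence $f_i$ is not cyclic.

Let $\mathcal M$ be the closed linear span of the subspaces $[f_i]$, $i\le n$. By \eqref{orth}, every $\ell_j$ vanishes on $z\mathcal M$, and $\ell_j(f_i)=2^{-i}\delta_{ij}$. So the functions $f_i$, $i\le n$, are linearly independent modulo $z\mathcal M$, and $\ind\mathcal M\ge n$. This settles the case $n=\infty$.

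Let $n$ be finite. Since integral means increase with the radius,
$$
\|zF\|_p^p\ge2^{-p}\int_{|z|>1/2}|F|^p\,d\mu\ge2^{-p}\mu\{|z|>1/2\}\,\|F\|_p^p,\qquad F\in\Ap .
$$
Thus $z\mathcal M$ is closed, and so is $z\mathcal M+\operatorname{span}\{f_1,\dots,f_n\}$. The latter space contains all polynomial multiples of $f_1,\dots,f_n$, and therefore equals $\mathcal M$. Hence $\ind\mathcal M=n$.
\end{proof}

\end{document}
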